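\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\D}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\mathbf e}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\title{Heat Conduction by Rough Collisions\thanks{Mathematics Subject Classification: 82C05; 37C83; 82C70. Keywords: Fourier's law, Green--Kubo formula, rough billiards, heat equation.}}
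\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a deterministic, translation-invariant Hamiltonian chain whose Green--Kubo thermal conductivity exists and is finite and positive. Under diffusive scaling its energy correlations converge to the heat kernel, and every finite ring is ergodic on each of its energy surfaces. The system is a billiard. Each site carries a massless particle, and neighbors exchange energy in elastic collisions governed by a fixed countable family of perforated mirrors. There is no noise or external forcing, and no parameter depends on the scale of observation. We obtain the mirrors by replacing a random collision law with geometric microstructure in infinitely many stages. The main estimate shows that, as long as a little randomness is kept in reserve, such a replacement barely changes energy transport, uniformly in frequency and wave number.
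\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

\subsubsection{Heat conduction}

According to Fourier's law, heat flows at a rate proportional to the temperature gradient. Deriving this law from reversible mechanics is an old problem \cite{BLR,Simon}. Its most basic part is to show that the constant of proportionality exists. Linear response theory expresses it by the Green--Kubo formula, as the asymptotic variance per unit time of the energy current in equilibrium. One would like to prove, for some interacting Hamiltonian system, that this limit exists, is neither zero nor infinite, and governs the spreading of energy. Canestrari, Liverani and Olla \cite{CLO} record that even existence has not been established for a fully deterministic model.

The difficulty is that the current must be controlled for infinitely long times in an infinite system. Chaos or randomness that is understood only over bounded times says nothing about the Green--Kubo limit. We overcome this difficulty for a billiard built for the purpose.

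\subsubsection{Model and main results: informal description}

Picture a row of identical cells, each containing one particle that moves like a ray of light, with energy $|p|$. Flat mirrors inside a cell turn the particle without changing its energy. Two neighboring particles collide elastically when their joint position reaches a flat mirror in the product of the two cells, and this transfers energy between them. Each mirror is riddled with holes on infinitely many scales. There are countably many mirrors, of small total area.

Our main results (Theorems \ref{thm:gk}--\ref{thm:erg}) say that the mirrors can be chosen once and for all so that:
\begin{enumerate}[label=(\Roman*)]
\item the Green--Kubo conductivity exists and lies in $(0,\infty)$;
\item small disturbances of equilibrium obey the heat equation, with the coefficient given by the Green--Kubo formula;
\item a finite ring has no conserved quantity besides its energy.
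\end{enumerate}
Property (III) shows that the randomness is not supplied by a subsystem with a separately conserved energy.

\subsubsection{Organization of the paper}

Earlier work is reviewed in \S\ref{ss:earlier}, and the model and theorems are stated in \S\ref{ss:model}. In \S\ref{s:elem} we embed the model in a class of partly random systems and establish their basic properties. The theorems are proved in \S\ref{s:proofs}, apart from one lemma on a reference exchange model, which is proved in \S\ref{s:ref}.

\subsection{Earlier work}\label{ss:earlier}

\subsubsection{Rough billiards}

Specular reflection from a finely grooved surface converges weakly to a reversible Markov kernel. This was developed by Feres \cite{Feres}. Plakhov \cite{Plakhov} and Angel, Burdzy and Sheffield \cite{ABS} proved that essentially every reversible kernel arises in this way. Rudzis \cite{Rudzis} carried the principle over to collisions of rigid bodies, by viewing a collision as a reflection from microstructure in configuration space. In his setting the limiting kernels randomly redistribute energy between degrees of freedom.

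That idea, realizing a random exchange of energy by elastic collisions at a fine scale, is the starting point of this paper. The results just cited describe one collision as the scale tends to zero. We need a single fixed geometry that imitates the random law for all time and in infinite volume.

\subsubsection{Fourier's law}

For non-interacting particles, diffusion was proved by Bunimovich and Sinai \cite{BS}. Confined particles that collide with their neighbors were introduced in \cite{BLPS} and proposed as a model of heat conduction by Gaspard and Gilbert \cite{GG}. Our model has the same architecture. For weakly coupled geodesic flows on a finite lattice, Dolgopyat and Liverani \cite{DL} derived a stochastic equation for the energies as the coupling vanishes. Results for hard spheres require the density to vanish; see the survey \cite{BGSS}.

At fixed parameters, most results rely on noise. Examples are the solvable model of Kipnis, Marchioro and Presutti \cite{KMP}, the existence theorem for the conductivity in \cite{BO}, and the equilibrium fluctuation theorem in \cite{OS}.

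Two deterministic results are closest to ours. Bricmont and Kupiainen \cite{BK} proved diffusion for non-Hamiltonian coupled maps in which a conserved quantity is driven by chaotic variables. Canestrari, Liverani and Olla \cite{CLO} obtained the heat equation for the mean energy of a harmonic chain of length $N$ in an external chaotic magnetic field varying on a time scale below $N^{-6}$. Both allow initial data that ours does not. Neither concerns a fixed autonomous Hamiltonian.

\subsubsection{Borrowed techniques}

The comparison of sparse random obstacles with a jump process goes back to Gallavotti \cite{Gal}, and its quenched form to \cite{BBS}. We use the monotone quadratic form of dispersing billiards \cite{LW}, polynomial duality for energy exchange \cite{KMP}, and the sector condition and $H_{-1}$ norms of Kipnis and Varadhan, for which see \cite{KLO}. Lemma \ref{lem:dual} is a version of Varadhan's characterization of closed forms. The successive approximation follows the pattern of Anosov and Katok \cite{AK}, and is close in spirit to the iterated homogenization of Armstrong and Vicol \cite{AV}.

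\subsection{The mirror chain}\label{ss:model}

\subsubsection{Cells and mirrors}

Particles are indexed by $\Z$, or by a ring $\Z_N$ with $N\ge3$. Particle $i$ has position $q_i\in\R^2/\Z^2$, momentum $p_i\in\R^2\setminus\{0\}$, energy $e_i=|p_i|$ and velocity $v_i=p_i/|p_i|$. The Hamiltonian is $\sum_i|p_i|$, supplemented by hard obstacles.

Identify the torus with $[0,1)^2$, and put $W_-=(0,\frac14)^2$ and $W_+=(\frac12,\frac34)^2$. A \emph{place} is a site $i$ or a bond $(i,i+1)$. Its position $q$ is $q_i$ or $(q_i,q_{i+1})$, and its momentum $p$ and velocity $v$ are defined likewise. Its energy is $e_i$ or $e_i+e_{i+1}$. The \emph{chamber} of a site is $(0,1)^2\subset\R^2$, and the chamber of a bond is $W_+\times W_-\subset\R^4$.

A \emph{plate} $\Gamma$ is a nonempty intersection of a chamber with an affine hyperplane. In the bond chamber we require both $\R^2$-components of the normal to be nonzero. Surface measure on plates is written $|\cdot|$.

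\begin{definition}
A \emph{mirror system} is a countable family of relatively closed sets $M_\Gamma\subset\Gamma$, on distinct plates, whose total area $\sum_\Gamma|M_\Gamma|$ is finite.
\end{definition}

\subsubsection{Phase space and dynamics}

The same mirrors are used at every site and at every bond. Particles move freely until the position of some place reaches a mirror, with unit normal $n$. The momentum of that place then jumps to
\begin{equation}\label{eq:refl}
p'=p+\lambda n,\qquad\text{where $\lambda\ne0$ is chosen to conserve energy.}
\end{equation}
The energy is a norm with gradient $v$, so $\lambda$ exists and is unique when $n\cdot v\ne0$. This is the usual symplectic law of frictionless elastic impact.

Under the Gibbs measure $\nu_T$ at temperature $T$, the particles are independent, with density proportional to $e^{-|p|/T}$. Thus $e_i$ has mean $2T$ and variance $2T^2$. We show in \S\ref{s:elem} that the dynamics is defined $\nu_T$-almost everywhere and preserves $\nu_T$.

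\subsubsection{Main results}

On the infinite chain in equilibrium, let $J_x(t)$ be the net energy passed from particle $x$ to particle $x+1$ during $[0,t]$. Put
\[
c(x,t)=\frac{\Cov(e_x(t),e_0(0))}{2T^2},\qquad \hat c(k,t)=\sum_{x\in\Z}e^{ikx}c(x,t).
\]
The function $c(x,t)$ is the first-order response of the mean energy at $(x,t)$ to heating site $0$ at time $0$.

\begin{theorem}\label{thm:gk}
There are a mirror system, of arbitrarily small total area, and a constant $D\in(0,\infty)$ such that for every $T>0$
\[
\kappa:=\lim_{t\to\infty}\frac1{2T^2t}\sum_{x\in\Z}\E\big[J_x(t)J_0(t)\big]=2D .
\]
\end{theorem}

The factor $2$ is the heat capacity. The next two theorems hold for the same mirror system.

\begin{theorem}\label{thm:heat}
For every $k\in\R$ and $t\ge0$,
\begin{equation}\label{eq:heat}
\lim_{\epsilon\to0}\hat c(\epsilon k,t/\epsilon^2)=e^{-Dk^2t}.
\end{equation}
Moreover,
\begin{equation}\label{eq:static}
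\lim_{k\to0}\ \lim_{z\downarrow0}\ k^2\int_0^\infty e^{-zt}\hat c(k,t)\,dt=\frac1D .
\end{equation}
\end{theorem}

Formula \eqref{eq:static} is the stationary form of Fourier's law in linear response. A weak, steady and slowly varying heat source $h$ produces the energy profile solving $-D\partial_x^2e=h$.

\begin{theorem}\label{thm:erg}
For every $N\ge3$, the dynamics on $\Z_N$ is ergodic on each surface of positive total energy.
\end{theorem}

\begin{remark}
The results have three limitations. The mirrors are constructed and irregular. The proof uses that speeds are bounded above and below, so it does not cover the kinetic energy $|p|^2/2$. Finally, we treat equilibrium fluctuations and linear response in the bulk, and make no claim about macroscopic temperature differences or boundary reservoirs.
\end{remark}

\subsubsection{Outline of proof of main results}

\emph{Step 1.} We allow plates to reflect with a probability between $0$ and $1$, and we add a ``haze'' of random reflections. Half of the haze can be traded for many faint plates. A faint plate can in turn be traded for a finely perforated plate that reflects almost surely. Each trade is accurate over bounded times (Lemma \ref{lem:trade}).

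\emph{Step 2.} Any remaining randomness makes the dynamics comparable, from above and below, with a solvable exchange model. The constants do not depend on the fineness of the perforation (Lemmas \ref{lem:upper} and \ref{lem:lower}).

\emph{Step 3.} These bounds upgrade accuracy over bounded times to uniform convergence of a diffusivity $\Delta(w,k)$ depending on frequency and wave number, up to and including $(0,0)$ (Lemma \ref{lem:cont}).

\emph{Step 4.} Repeating the trades removes all randomness. The diffusivity of the limiting system is a uniform limit of continuous functions, and the first two theorems follow from its continuity and positivity at $(0,0)$.

\section{Elementary Properties of the Billiard System}\label{s:elem}

All dynamics considered here commute with the dilation $p\mapsto Tp$. We therefore take $T=1$ and write $\nu=\nu_1$. Inner products are conjugate-linear in the first argument.

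\subsection{Translucent media}

\begin{definition}
A \emph{finite medium} $\m=(\theta,(b_\Gamma))$ consists of a number $\theta\in[0,1]$ and Borel functions $b_\Gamma:\Gamma\to[0,1]$ on finitely many plates. Its \emph{transparency} is $\alpha=\prod_\Gamma(1-\sup b_\Gamma)$. It is \emph{regular} if $\theta>0$, $\alpha>0$, and each $b_\Gamma$ is constant on the open cells of some dyadic grid, in fixed Euclidean coordinates on $\Gamma$. A family of regular media is \emph{uniformly regular} if $\theta$ and $\alpha$ are bounded away from zero.
\end{definition}

A finite medium defines a Markov process $\omega(t)=(q_i(t),p_i(t))_i$, with semigroup $P_t$, through two kinds of noise.
\begin{itemize}
\item Each place has, for each plate $\Gamma$, a sequence of independent uniform variables in $[0,1]$. If its $l$-th arrival at $\Gamma$ is at the point $x$, it reflects when the $l$-th variable is below $b_\Gamma(x)$. Otherwise it passes through.
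\item Each place has a Poisson clock of rate $2$. When the clock rings, a uniform unit vector $n$ is drawn. If the position lies in the chamber, the reflection \eqref{eq:refl} occurs with probability $\theta|n\cdot v|/2$. We call this the \emph{haze}.
\end{itemize}

Let $\sigma$ be the finite measure on plates induced by $dn\,da$ on the hyperplanes $\{n\cdot x=a\}$, where $dn$ is the uniform probability. The haze can be described by saying that every plate $\Gamma$ reflects with the infinitesimal probability $\theta\,\sigma(d\Gamma)$.

Write the generator of the haze as $\theta S$, where $S$ is a sum over places. Radial projection from $p$ shows that, inside a chamber of dimension $d$, the jump rate of $S$ has density
\begin{equation}\label{eq:kernel}
c_d\,\frac{|n\cdot v|\,|n\cdot v'|}{|p-p'|^{d-1}},\qquad n=\frac{p-p'}{|p-p'|},
\end{equation}
with respect to Liouville measure on the energy shell of the place. This expression is symmetric. Hence on a ring $S$ is bounded, self-adjoint and nonpositive in $L^2(\nu)$.

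We regard a mirror system as a medium with $\theta=0$ and $b_\Gamma=1_{M_\Gamma}$. Setting $b_\Gamma=0$ on absent plates, define
\[
d(\m,\m')=|\theta-\theta'|+\sum_\Gamma\int_\Gamma|b_\Gamma-b'_\Gamma| .
\]

\begin{proposition}\label{prop:exist}
On $\Z_N$, the process of a finite medium or mirror system started from $\nu$ is almost surely defined for all time, with finitely many reflections in bounded intervals. It is stationary, and invariant under reversing time and momenta. The path laws on $[0,t]$ for $\m$ and $\m'$ differ in total variation by at most $CNt\,d(\m,\m')$.
\end{proposition}

\begin{proof}
Take first a finite medium with $\theta=0$. On the states in which some place lies on a plate, consider the flux of $\nu$, which has density $|n\cdot v|$. This measure is finite and is preserved by free flight to the next arrival.

In terms of tangential momentum and energy, the flux has the same expression on the two sheets $n\cdot v>0$ and $n\cdot v<0$. Reflection exchanges these sheets. So passing, reflecting, and their mixture with probability $b_\Gamma(x)$ all preserve the flux. It follows that tangential arrivals, simultaneous arrivals and vanishing momenta have probability zero. By Poincar\'e recurrence the flight times have infinite sum. The process is thus the suspension of a stationary chain, apart from free orbits that meet no plate. Adding the bounded reversible jumps $\theta S$ preserves these properties. Time reversal follows from the symmetry of \eqref{eq:refl} and \eqref{eq:kernel}.

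In the stationary process, a given place arrives at a set $A\subset\Gamma$ at mean rate at most $C|A|$. Run two finite media with common noise until they first disagree. The probability of disagreement by time $t$ is at most $CNt\,d(\m,\m')$.

For a mirror system, the path laws of its finite subsystems are therefore Cauchy in total variation. Under the limit law there are finitely many reflections, and they occur exactly at the arrivals at the sets $M_\Gamma$. Such a path is determined by its initial state. All the assertions pass to the limit.
\end{proof}

\subsection{Finite speed of propagation}\label{ss:local}

Put $t_0=1/10$, so that the distance between $W_+$ and $W_-$ exceeds $2t_0$. Call the bond $(i,i+1)$ \emph{armed} if, at time $0$, $q_i$ is within $t_0$ of $W_+$ and $q_{i+1}$ is within $t_0$ of $W_-$. Two armed bonds cannot share a site, and only armed bonds can reflect during $[0,t_0]$. In this interval the system therefore splits into isolated particles and isolated pairs.

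By iteration, the state of site $i$ at time $t$ depends only on the data and noise within distance $\lceil t/t_0\rceil$ of $i$. This defines the stationary process on $\Z$. Over a bounded time, it agrees locally with the process on any large ring.

\subsection{Absence of repeated hits}

By \emph{two replicas} we mean two stationary processes on a ring that start with the same energies and are otherwise independent.

\begin{lemma}\label{lem:norepeat}
In a finite medium, the points at which two replicas arrive at a given plate are almost surely all distinct. Arrivals at all places and in both replicas are counted.
\end{lemma}

\begin{proof}
Regard each haze reflection as a reflection from a plate through the current position. An \emph{itinerary} lists the places, plates, lifts to the covering space and outcomes of finitely many consecutive events. Given the itinerary, the path is a smooth function of the initial state on an open set, and its evolution is symplectic. The joint law of the initial state and $m$ haze plates is absolutely continuous with respect to $\nu\otimes\sigma^m$. So we may fix the itinerary and show that coincidences are Lebesgue null.

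Consider arrival points $X,X'$ of one replica, at times $s<s'$. Suppose $X=X'$ on a set of positive measure. At a density point of this set, $dX=dX'$. Let $i$ be a particle involved in the first arrival. Choose $a\ne0$ in its coordinate plane, orthogonal to its outgoing velocity.

As a function of the state just after time $s$, the quantity $a\cdot X$ has differential $a\cdot dq_i$. Its Hamiltonian vector field is $\delta q=0$, $\delta p_i=-a$, which is tangent to the energy surface. The linearized evolution carries this vector to the Hamiltonian vector field of $a\cdot X'$. At time $s'$ the latter has $\delta q=0$, because $X'$ does not depend on momentum when the position is already on the plate.

Now follow the quantity $\delta q\cdot\delta p$. In free flight its derivative is
\[
\sum_l\frac{|\delta p_l|^2-(v_l\cdot\delta p_l)^2}{|p_l|}\ge0,
\]
and this is strictly positive just after $s$. The quantity is unchanged by a reflection. Indeed, since $v\cdot\delta p=0$, we may add a multiple of the flow direction to make $\delta q$ tangent to the plate. The reflection then fixes $\delta q$ and changes $\delta p$ along the normal. Hence $\delta q\cdot\delta p>0$ at time $s'$, a contradiction.

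For coincidences between replicas, condition on the first replica and on the initial momenta of the second. Flat plates create no momentum variation from a position variation. So for a fixed itinerary the positions at later times depend invertibly on the initial positions, and each arrival point is a nonconstant affine function of them. It equals a prescribed point only on a null set.
\end{proof}

\subsection{Fourier spaces and the diffusivity}\label{ss:fourier}

Let $\Pi$ be conditional expectation given all energies, and let $\Pi^\perp=I-\Pi$. Let $\Pi_\ev$ be conditional expectation given the sums $e_{2i}+e_{2i+1}$, and $\Pi_\od$ the same for the sums $e_{2i-1}+e_{2i}$. Our reference model is
\[
Q=\tfrac12(\Pi_\ev+\Pi_\od),\qquad \D(f)=\ip f{(I-Q)f}=\|\Pi^\perp f\|^2+\D(\Pi f).
\]
For a medium, put
\[
R=\int_0^\infty e^{-t}P_t\,dt,\qquad B=I-R .
\]

Let $\tau_x$ denote translation, so that $\tau_xe_0=e_x$. For $k\in[-\pi,\pi]$, let $\cH_k$ be the Hilbert space obtained from local mean-zero functions in $L^2(\nu)$ with the product
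\[
\ip fg_k=\sum_xe^{ikx}\,\E[\bar f\,\tau_xg].
\]
This is the limit of the $L^2$ products of the wave packets $N^{-1/2}\sum_{x=1}^Ne^{ikx}\tau_xf$ and the corresponding packets for $g$. The operators $P_t,\Pi,Q$ commute with translations and preserve locality, so they act as contractions on $\cH_k$. We write $\D_k$ for the form of $I-Q$ there.

We shall prove inequalities between such operators on large rings, with constants independent of $N$. By \S\ref{ss:local} and dominated convergence in $t$, they hold for local functions on $\Z$. By taking wave packets, they hold in every $\cH_k$ with the same constants.

Let $\e=(e_0-2)/\sqrt2$ and $s_k=|1-e^{ik}|^2$. Then
\begin{equation}\label{eq:mode}
\|\e\|_k=1,\qquad (I-Q)\e=\tfrac14s_k\e,\qquad \hat c(k,t)=\ip\e{P_t\e}_k .
\end{equation}
The last quantity is real, by time reversal. For $0<w\le1$ and $k\ne0$, define the real number $\Delta_\m(w,k)$ by
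\begin{equation}\label{eq:Delta}
\ip\e{(w+B)^{-1}\e}_k=\frac1{w+s_k\Delta_\m(w,k)} .
\end{equation}
Expand the inverse in powers of $R$ and use $R^m=\int_0^\infty\frac{t^{m-1}}{(m-1)!}e^{-t}P_t\,dt$. This shows that the left side of \eqref{eq:Delta} is positive, and that
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-zt}\hat c(k,t)\,dt=\frac{(1+w)\big(1-s_k\Delta_\m(w,k)\big)}{w+s_k\Delta_\m(w,k)},\qquad z=\frac w{1+w}.
\end{equation}

\section{Proofs of Main Results}\label{s:proofs}

\subsection{Construction of the mirrors}

Write $\m_j\Rightarrow\m$ if, on every ring and for almost every $t>0$,
\begin{equation}\label{eq:conv}
\Pi(fP^{\m_j}_tg)\to\Pi(fP^\m_tg)\quad\text{in $L^2(\nu)$, for all bounded }f,g .
\end{equation}
We deduce the theorems from the following two lemmas and the last assertion of Lemma \ref{lem:lower}. Their proofs occupy the rest of the paper.

\begin{lemma}\label{lem:trade}
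Let $\m=(\theta,(b_\Gamma))$ be regular. There is a uniformly regular sequence $\m_j\Rightarrow\m$ of each of the following kinds.
\begin{enumerate}[label=(\roman*)]
\item The haze is $\theta/2$, the old plates are unchanged, and the new plates satisfy $\sum\int b_\Gamma\le C\theta$, with an absolute constant $C$.
\item Given $\beta\in(0,1)$ with $\beta\ge\sup b_\Gamma$ for all $\Gamma$, the haze is unchanged and $b_\Gamma$ is replaced by $\beta1_{M^j_\Gamma}$. Here $M^j_\Gamma$ is a finite union of relatively closed dyadic cells in the support of $b_\Gamma$, and $\beta|M^j_\Gamma|\to\int b_\Gamma$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cont}
If $\m$ is regular, $\Delta_\m$ extends to a strictly positive continuous function on $[0,1]\times[-\pi,\pi]$. If in addition $\m_j\Rightarrow\m$ and the $\m_j$ are uniformly regular, then $\Delta_{\m_j}\to\Delta_\m$ uniformly.
\end{lemma}

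Choose a list $f_1,f_2,\dots$ of bounded real functions on rings. For each $N\ge3$, those living on $\Z_N$ are to be dense in the real orthogonal complement of the functions of total energy. Put
\[
A_\m(f,z)=z\int_0^\infty e^{-zt}\ip f{P_tf}\,dt .
\]
For regular $\m$, Lemma \ref{lem:lower} and the mean ergodic theorem give $A_\m(f_l,z)\to0$ as $z\downarrow0$. For fixed $z$, the quantity $A_\m(f_l,z)$ is continuous under $\Rightarrow$.

Let $\m_0$ have haze $\theta_0\in(0,1]$ and no plates. Suppose $\m_n$ is regular, with haze $\theta_n=2^{-n}\theta_0$. Choose $z_n>0$ so that $A_{\m_n}(f_l,z_n)<2^{-n}$ for $l\le n$. Apply Lemma \ref{lem:trade}(i), and then (ii) with some $\beta_{n+1}\ge1-2^{-n-1}$. By going far enough along both sequences, we obtain a regular medium $\m_{n+1}$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\|\Delta_{\m_{n+1}}-\Delta_{\m_n}\|_\infty\le2^{-n-2}\min\Delta_{\m_0}$;
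\item step (ii) changes the integrals $\int b_\Gamma$ by at most $\theta_n$ in total;
\item $A_{\m_{n+1}}(f_l,z_m)<2^{-m}$ whenever $l\le m\le n$.
\end{enumerate}

At every stage, $\sum_\Gamma\int b_\Gamma\le C\theta_0$. Once a plate has appeared, its function at stage $n$ is $\beta_n1_{M_\Gamma^{(n)}}$, where the closed sets $M_\Gamma^{(n)}$ decrease. From stage $n$ to $n+1$, the positive parts of the changes on old plates have total integral at most $C(1-\beta_n)$. By (b), the negative parts exceed this by at most $\theta_n$. Hence $d(\m_n,\m_{n+1})\le C2^{-n}$.

It follows that $\m_n$ converges in $d$ to the mirror system $\m_\infty$ given by
\[
M_\Gamma=\bigcap_nM_\Gamma^{(n)},
\]
whose total area is at most $C\theta_0$. By Proposition \ref{prop:exist}, \S\ref{ss:local} and the finiteness of all moments of $\nu$, the functions $\hat c(k,t)$ converge to those of $\m_\infty$. By \eqref{eq:laplace} and (a),
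\begin{equation}\label{eq:final}
\Delta:=\Delta_{\m_\infty}\text{ extends to a strictly positive continuous function on }[0,1]\times[-\pi,\pi].
\end{equation}
Set $D=\Delta(0,0)$.

\begin{proof}[Proof of Theorem \ref{thm:gk}]
Let $V(t)=\frac14\|J_0(t)\|_0^2$. We must show that $V(t)/t\to D$.

Conservation of energy gives $1-\hat c(k,t)=\frac14s_k\|J_0(t)\|_k^2$. The norm $\|J_0(t)\|_k$ is subadditive in $t$, by stationarity. It is bounded for $t\le t_0$, by \S\ref{ss:local}. So it is at most $C(1+t)$. From \eqref{eq:laplace},
\[
z\int_0^\infty e^{-zt}\,\tfrac14\|J_0(t)\|_k^2\,dt=\frac{(1+w)\Delta(w,k)}{w+s_k\Delta(w,k)} .
\]
Letting $k\to0$ gives $z^2\int_0^\infty e^{-zt}V(t)\,dt=\Delta(w,0)$, which tends to $D$ as $z\downarrow0$. Since $V\ge0$, Karamata's Tauberian theorem yields $\int_0^tV\sim Dt^2/2$.

Averaging $V(t)\le2V(s)+2V(t-s)$ over $s\in[0,t]$ now gives $V(t)\le C(1+t)$. Therefore
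\[
\big|\sqrt{V(s)}-\sqrt{V(t)}\big|\le C\sqrt{1+\delta t}\qquad\text{for }t\le s\le(1+\delta)t .
\]
The mean of $V$ over this interval is asymptotic to $(1+\delta/2)Dt$. Letting $t\to\infty$ and then $\delta\to0$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
Formula \eqref{eq:static} follows at once from \eqref{eq:laplace} and \eqref{eq:final}. For \eqref{eq:heat} we may assume $k\ne0$. By stationarity, $t\mapsto\hat c(\epsilon k,t/\epsilon^2)$ is the characteristic function of a symmetric probability measure $\rho_\epsilon$. The same two formulas give
\[
\int\frac z{z^2+\xi^2}\,\rho_\epsilon(d\xi)\longrightarrow\frac1{z+Dk^2}\qquad\text{for all }z>0 .
\]
These integrals determine a finite symmetric measure. So every vague limit point of $\rho_\epsilon$ is the Cauchy law of scale $Dk^2$. This law has mass one, so the characteristic functions converge.
\end{proof}

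\begin{proof}[Proof of Theorem \ref{thm:erg}]
By (c) and Proposition \ref{prop:exist}, $A_{\m_\infty}(f_l,z_m)\le2^{-m}$ for all $m\ge l$. By the spectral theorem, $A_{\m_\infty}(f,z)$ is at least the squared norm of the projection of $f$ onto the invariant functions. Hence every invariant function depends only on the total energy. Dilation conjugates the flows on different energy surfaces, so each of them is ergodic.
\end{proof}

\subsection{Replacing noise by microstructure}

\begin{proof}[Proof of Lemma \ref{lem:trade}]
\emph{Step 1: reduction to two replicas.} We choose the new medium $\m'$ at random. Run two replicas in the same $\m'$, and let $Y_1,Y_2$ be their values of $f(\omega(0))g(\omega(t))$, where $f,g$ are real. With $G_\m=\Pi(fP_t^\m g)$,
\[
\E\|G_{\m'}-G_\m\|^2=\E[Y_1Y_2]-2\,\E[Y_1G_\m]+\|G_\m\|^2 .
\]
This tends to zero if the law of the replicas on $[0,t]$, averaged over $\m'$, converges in total variation to their law in $\m$.

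Suppose it does. Take a countable dense family of pairs $f,g$ on each ring, and integrate against $e^{-t}dt$. We can then select realizations, and a subsequence of them, satisfying \eqref{eq:conv}. They may be taken from any events whose probabilities tend to one.

\emph{Step 2: faint plates.} Halve the haze. Add a Poisson family of plates with intensity $\frac\theta{2\epsilon}\sigma$, each with $b_\Gamma\equiv\epsilon$.

In $\m$, split the haze into two independent halves and mark the reflections of one half. In $\m'$, mark the reflections from new plates. For a pair of paths, let $\Gamma_1,\dots,\Gamma_m$ be the plates of the marked reflections. Let $n(\Gamma)$ count the arrivals at $\Gamma$, over all places and both paths. Under $\m$, almost surely the $\Gamma_l$ are distinct and $\int n\,d\sigma<\infty$. On such paths, Mecke's formula for Poisson processes gives the density of the averaged law relative to the law in $\m$:
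\[
\prod_{l=1}^m(1-\epsilon)^{n(\Gamma_l)-1}\,
\exp\Big(\frac\theta2\int\Big[n-\frac{1-(1-\epsilon)^n}\epsilon\Big]d\sigma\Big).
\]
This tends to $1$ as $\epsilon\to0$. Fatou's lemma then gives convergence in total variation.

With probability tending to one, there are at most $C\theta/\epsilon$ new plates. In that case their integrals sum to at most $C\theta$, and the transparency is at least $\alpha(1-\epsilon)^{C\theta/\epsilon}$. This proves (i).

\emph{Step 3: perforation.} Divide each plate into dyadic cells of mesh $2^{-j}$. Keep each cell independently with probability $b_\Gamma/\beta$, and let the kept cells reflect with probability $\beta$.

Reveal each cell when it is first visited. The first visit causes a reflection with probability $b_\Gamma$. So the replicas can be coupled with those in $\m$ until some cell is visited twice. In $\m$ there are finitely many arrival points before time $t$, and they are distinct by Lemma \ref{lem:norepeat}. The probability of a second visit therefore tends to zero as $j\to\infty$.

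The law of large numbers gives $\beta|M_\Gamma^j|\to\int b_\Gamma$ in probability. The transparency is at least a fixed power of $1-\beta$. This proves (ii).
\end{proof}

\subsection{Comparison with the reference model}

\begin{lemma}\label{lem:upper}
There is an absolute constant $C$ such that, for every finite medium and every even $N$,
\[
|\ip f{(I-P_t)g}|\le C(1+t)^2\,\D(f)^{1/2}\D(g)^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose first that $t\le t_0$. Let $\omega'$ be the state at time $t$ obtained from the same data and noise with all odd bonds switched off. It has law $\nu$. The states $\omega(0)$ and $\omega'$ have the same energy on every even bond.

The states $\omega'$ and $\omega(t)$ have the same energy on every odd bond. Indeed, if that bond is armed, its energy is conserved in both evolutions. If it is not, each of its particles has the same history in both.

For general $t$, iteration gives states $\omega^0=\omega(0),\dots,\omega^{2m}=\omega(t)$, with $m=\lceil t/t_0\rceil$. Each has law $\nu$. Consecutive states $\omega^l,\omega^{l+1}$ agree on the range of $\Pi_l$, which is alternately $\Pi_\ev$ and $\Pi_\od$.

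The increment $g(\omega^l)-g(\omega^{l+1})$ therefore has norm at most $2\|(I-\Pi_l)g\|$, and it is orthogonal to $(\Pi_lf)(\omega^l)$. The same bound for the increments of $f$ gives
\[
\|f(\omega^0)-(\Pi_lf)(\omega^l)\|\le C(l+1)\D(f)^{1/2}.
\]
Apply the Cauchy--Schwarz inequality and sum over $l$.
\end{proof}

\begin{lemma}\label{lem:lower}
For a uniformly regular family of media there is $c>0$ such that, whenever $6$ divides $N$,
\[
\re\ip f{Bf}\ge c\,\D(f),\qquad \|R\,\Pi^\perp\|^2\le1-c .
\]
On every ring, each invariant $L^2$ function of a regular medium depends only on the total energy.
\end{lemma}

\begin{proof}
Write $\cE(f)=\re\ip f{Bf}$. By stationarity,
\begin{equation}\label{eq:E}
\cE(f)=\frac12\int_0^\infty e^{-t}\,\E|f(\omega(t))-f(\omega(0))|^2\,dt\le2\|f\|^2 .
\end{equation}
We repeatedly use that a tensor product of operators with spectra in $[0,1-c]\cup\{1\}$ has its spectrum in the same set.

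\emph{Step 1: dissipation by the haze.} The generator is $L=L_0+\theta S$, where $L_0$ generates the contraction semigroup without haze. With $u=Rf$ we have $f=u-Lu$, so
\[
\cE(f)=\|f-u\|^2+\re\ip u{-Lu}\ge\|f-u\|^2+\theta\ip u{-Su}.
\]
Let $S'$ be the part of $S$ belonging to any set of places. Since $0\le I-e^{S'}\le I$ and $I-e^{S'}\le-S$,
\begin{equation}\label{eq:haze}
\ip f{(I-e^{S'})f}\le2\|f-u\|^2+2\ip u{-Su}\le\frac2\theta\,\cE(f).
\end{equation}

\emph{Step 2: directions.} Let $S'$ be the sum over sites. By \eqref{eq:kernel}, each term acts on the direction $v_i$ by a fixed convolution with almost everywhere positive density. Hence it has a spectral gap. Let $h$ be the conditional expectation of $f$ given all positions and energies. Then \eqref{eq:haze} gives $\|f-h\|^2\le C\cE(f)$. By \eqref{eq:E}, also $\cE(h)\le C\cE(f)$.

\emph{Step 3: positions.} Call a place \emph{clear} if its clock does not ring in $[0,t_0]$ and, for each plate $\Gamma$, its first three uniform variables exceed $\sup b_\Gamma$. This event depends only on the noise, and its probability is at least $e^{-2t_0}\alpha^3$. In free motion, a place crosses a given plate at most three times before $t_0$.

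Let $G_i$ be the event that the sites $i-1,i,i+1$ and the two bonds between them are clear. Denote its probability by $a$. If a bond at $i$ is armed, its two particles are isolated from the others, and on $G_i$ they move freely. So on $G_i$, whatever the initial state, particle $i$ moves freely up to time $t_0$ and influences no other particle.

Fix a residue class $F$ modulo $3$ and a time $t\in[t_0/2,t_0]$. The events $G_i$, $i\in F$, are independent. For each $i\in F$ for which $G_i$ occurs, draw a new uniform direction $\tilde v_i$. Replace the initial position by
\[
\tilde q_i=q_i+t(v_i-\tilde v_i),
\]
keeping the energy. The resulting state $\tilde\omega$ has law $\nu$ and is independent of the noise. Driven by the same noise, $\omega$ and $\tilde\omega$ reach the same positions and energies at time $t$. Therefore
\begin{equation}\label{eq:couple}
\E|h(\omega)-h(\tilde\omega)|^2\le4\,\E|h(\omega(t))-h(\omega(0))|^2 .
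\end{equation}

Let $U_t$ be averaging over a circle of radius $t$ on the torus. The transition from $q$ to $\tilde q$ is $\bigotimes_{i\in F}(1-a+aU_t^2)$. The Fourier multipliers of $U_t$ at nonzero frequencies have modulus less than $1$ and tend to zero, uniformly for $t\in[t_0/2,t_0]$. So the left side of \eqref{eq:couple} is at least $c\|h-\E_Fh\|^2$, where $\E_F$ averages over the positions in $F$. Integrate in $t$ and sum over the three classes. With Step 2, this gives
\[
\|\Pi^\perp f\|^2\le C\cE(f),\qquad\text{and hence}\qquad\cE(\Pi f)\le C\cE(f).
\]

\emph{Step 4: energies.} Consider a bond, normalized to have energy $1$. Suppose that $v_l\cdot v_l'\le0$ for both of its particles. Then
\[
(p-p')\cdot v\ge1,\qquad(p'-p)\cdot v'\ge1,\qquad|p-p'|\le2 .
\]
So \eqref{eq:kernel} is bounded below, however the energy is divided before and after the jump. Under $\nu$, the directions and the event of being in the chamber are independent of this division. The total jump rate is at most $2$.

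Consequently, if $S'$ is the sum over even bonds, each tensor factor of $\Pi e^{S'}\Pi$ dominates a fixed multiple of complete resampling of the division. It thus has a uniform spectral gap. Applying \eqref{eq:haze} to $\Pi f$ gives $\|(I-\Pi_\ev)\Pi f\|^2\le C\cE(f)$. The odd bonds are treated in the same way. Hence $\D(f)\le C\cE(f)$.

\emph{Step 5: conclusion.} We have $\|Rf\|^2\le\re\ip f{Rf}=\|f\|^2-\cE(f)$. When $\Pi f=0$, also $\D(f)=\|f\|^2$. This proves the second inequality.

On an arbitrary ring, an invariant function has $\cE(f)=0$. Repeat Step 3 with one site at a time and Step 4 with one bond at a time. Then $f$ depends only on the energies and is unchanged by redistribution across any bond. So it depends only on their sum.
\end{proof}

\subsection{Continuity of the diffusivity}

Let $L_m$ be the Laguerre polynomials with parameter $1$. They are orthogonal for the law of $e_0$, with $\E L_m^2=m+1$. Let $\cP$ be the linear span of the products $\prod_iL_{a_i}(e_i)$ of finite degree $\sum_ia_i\ge2$. Its image is dense in $\Pi\cH_k\ominus\mathbb C\e$. For $\psi\in\cP$ and a local mean-zero function $r$, put
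\[
\|\psi\|_{w,k}^2=w\|\psi\|_k^2+\D_k(\psi),\qquad
\|r\|^*_{w,k}=\sup\{|\ip\psi r_k|:\psi\in\cP,\ \|\psi\|_{w,k}\le1\}.
\]
A function of the energies in a finite interval $\Lambda$ is \emph{balanced} if its conditional mean given $\sum_{i\in\Lambda}e_i$ is zero. Lemma \ref{lem:dual} below says that the dual norm of balanced functions is upper semicontinuous in $(r,w,k)$.

\begin{proof}[Proof of Lemma \ref{lem:cont}]
Let $(w_j,k_j)\to(w,k)$, with $w_j>0$ and $k_j\ne0$. We show that $\Delta_{\m_j}(w_j,k_j)$ has a positive limit depending only on $\m,w,k$. Taking $\m_j=\m$ then gives the continuous extension. The general case gives uniform convergence, by compactness. All constants below are independent of $j$.

\emph{Step 1: elimination of positions and directions.} By block inversion, $\Pi(w+B)^{-1}\Pi=(w+B_w)^{-1}$ on $\Pi\cH_k$, where
\begin{equation}\label{eq:schur}
B_w=\Pi B\Pi-\sum_{m\ge0}(1+w)^{-m-1}\,\Pi B\Pi^\perp(\Pi^\perp R\,\Pi^\perp)^m\,\Pi^\perp B\Pi .
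\end{equation}
The series converges geometrically, by Lemma \ref{lem:lower}. By Lemma \ref{lem:upper}, both $\|\Pi^\perp Bg\|_k$ and $\|\Pi^\perp B^*g\|_k$ are at most $C\D_k(g)^{1/2}$.

Given $g\in\Pi\cH_k$, let $g'\in\Pi^\perp\cH_k$ solve $\Pi^\perp(w+B)(g+g')=0$. Then $\ip g{B_wg}_k=\ip{g+g'}{B(g+g')}_k+w\|g'\|_k^2$. We conclude that
\begin{equation}\label{eq:elliptic}
|\ip f{B_wg}_k|\le C\,\D_k(f)^{1/2}\D_k(g)^{1/2},\qquad \re\ip g{B_wg}_k\ge c\,\D_k(g).
\end{equation}

\emph{Step 2: a formula for $\Delta$.} Let $B_j$ denote $B_{w_j}$ for the medium $\m_j$, acting on $\Pi\cH_{k_j}$. Put $\eta_j=\e/(1-e^{ik_j})$, so that $\D_{k_j}(\eta_j)=\frac14$ by \eqref{eq:mode}. By the Lax--Milgram lemma there is a unique $\chi_j\perp\e$ with
\begin{equation}\label{eq:cell}
\ip\psi{B_j(\eta_j+\chi_j)+w_j\chi_j}_{k_j}=0\qquad\text{for all }\psi\in\cP .
\end{equation}
Thus $(w_j+B_j)(\eta_j+\chi_j)$ is a multiple of $\e$. Comparing with \eqref{eq:Delta},
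\begin{equation}\label{eq:formula}
\begin{split}
\Delta_{\m_j}(w_j,k_j)&=\ip{\eta_j}{B_j(\eta_j+\chi_j)}_{k_j}\\
&=\ip{\eta_j+\chi_j}{B_j(\eta_j+\chi_j)}_{k_j}+w_j\|\chi_j\|^2_{k_j}.
\end{split}
\end{equation}
Since $\e$ is an eigenvector of $Q$, \eqref{eq:elliptic} shows that this is at least $c/4$.

\emph{Step 3: local approximation.} Fix $\delta>0$. In \eqref{eq:schur}, keep finitely many terms, replace $B$ by $\int_0^{\ell}e^{-t}(I-P_t)\,dt$ with $\ell$ large, and modify $R=I-B$ accordingly. Call the result $B_j'$. By Lemmas \ref{lem:upper} and \ref{lem:lower}, the truncation can be chosen independently of $j$ so that
\begin{equation}\label{eq:trunc}
|\ip f{(B_j-B_j')g}_{k_j}|\le\delta\,\D_{k_j}(f)^{1/2}\D_{k_j}(g)^{1/2}.
\end{equation}

Put $K_t=\Pi P_t\Pi$, and expand $\Pi^\perp=I-\Pi$. The truncated expression vanishes when every $P_t$ is replaced by $I$. Hence $B_j'$ is a finite linear combination of integrals of operators
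\[
I-K_{t_1}\cdots K_{t_m}.
\]
The integrals are against fixed, compactly supported, integrable densities, and the coefficients are continuous in $w_j$. Each $K_t$ is a contraction, so by \eqref{eq:conv} these products converge strongly on local functions, for almost all times.

Let $\phi\in\cP$. By \S\ref{ss:local}, $B_j'\phi$ depends on the energies in an interval $\Lambda$ independent of $j$, and it converges in $L^2$. It is also balanced. Indeed, for large $\Lambda$ it can be computed on the ring obtained by closing $\Lambda$, and there $K_t$ preserves $\nu$ and the total energy.

Next, conservation of energy gives $B_j'\e=\gamma_j-\tau_{-1}\gamma_j$. Here $\gamma_j$ is the corresponding combination of conditional mean transfers across the bond $(0,1)$, divided by $\sqrt2$. It is local and homogeneous of degree one, and it has mean zero by time reversal. Hence it is balanced. It converges in $L^2$, because it is the conditional expectation, given the energies in $\Lambda$, of a fixed finite sum of translates of $B_j'\e$. In $\cH_{k_j}$ we have $B_j'\eta_j=\gamma_j$.

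Finally, for balanced $r$, the trigonometric polynomial $k\mapsto\ip\e r_k$ vanishes at $0$. Therefore $\ip{\eta_j}r_{k_j}$ is the value at $k_j$ of a trigonometric polynomial whose coefficients depend continuously on $r$.

Together with \eqref{eq:trunc}, these observations show that all the products
\[
\ip{\lambda\eta_j+\psi}{B_j(\mu\eta_j+\phi)}_{k_j},\qquad \lambda,\mu\in\mathbb C,\quad\psi,\phi\in\cP,
\]
converge. Denote the limit by $\mathfrak a(\lambda\eta+\psi,\mu\eta+\phi)$, where $\eta$ is a formal symbol. This form depends only on $\m,w,k$, and it inherits the bounds \eqref{eq:elliptic}.

\emph{Step 4: convergence.} In the completion of $\cP$ for $\|\cdot\|_{w,k}$, the Lax--Milgram lemma gives $\chi$ such that
\[
\mathfrak a(\psi,\eta+\chi)+w\ip\psi\chi_k=0\qquad\text{for all }\psi\in\cP .
\]
The second term is omitted when $w=0$. Choose $\phi\in\cP$ with $\|\phi-\chi\|_{w,k}\le\delta\le1$.

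By Step 3, the balanced functions $r_j=\gamma_j+B_j'\phi$ converge in $L^2$ to some $r$. By \eqref{eq:trunc} and the equation for $\chi$, we have $\|r+w\phi\|^*_{w,k}\le C\delta$. Lemma \ref{lem:dual} now gives
\[
\limsup_j\|r_j+w_j\phi\|^*_{w_j,k_j}\le C\delta .
\]
When $w=0$, we apply that lemma to $r_j$ alone and use $\|w_j\phi\|^*_{w_j,k_j}\le\sqrt{w_j}\,\|\phi\|_{k_j}$.

By \eqref{eq:trunc} again, $\phi$ solves \eqref{eq:cell} up to an error of dual norm at most $C\delta$, for large $j$. Coercivity gives $\|\chi_j-\phi\|_{w_j,k_j}\le C\delta$. By \eqref{eq:formula} and \eqref{eq:elliptic},
\[
\limsup_j\big|\Delta_{\m_j}(w_j,k_j)-\mathfrak a(\eta,\eta+\chi)\big|\le C\delta .
\]
Since $\delta$ was arbitrary, the lemma follows.
\end{proof}

\section{The Reference Exchange Model}\label{s:ref}

This section concerns only the operator $Q$, and does not use the billiard dynamics.

\begin{lemma}\label{lem:dual}
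Let $(w_j,k_j)\to(w,k)$ in $[0,1]\times[-\pi,\pi]$. Let $r_j\to r$ in $L^2(\nu)$ be mean-zero functions of the energies in a fixed interval $\Lambda$. If $w=0$, assume that they are balanced. Then
\[
\limsup_j\|r_j\|^*_{w_j,k_j}\le\|r\|^*_{w,k}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a uniform bound.} We claim that $\|r\|^*_{0,k}\le C_\Lambda\|r\|_{L^2}$ for all balanced $r$ and all $k$.

Let $\pi_b$ be the projection that resamples the division of energy across the bond $b$. The operator $\sum_{b\subset\Lambda}(I-\pi_b)$ has a bounded inverse on balanced functions. Sharp bounds are in \cite{Sasada}, but Doeblin's condition suffices here. To check it, scale the total energy to $1$. A sweep to the right followed by a sweep to the left brings any state, with probability bounded below, into a fixed compact subset of the open simplex. On compact subsets, one sweep has a density bounded below near its starting point. Finitely many further sweeps therefore give a common lower bound on the density.

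So we may assume that $r=(I-\pi_b)\varphi$ for a single bond $b$. Each translate of $r$ is then annihilated by $\Pi_\ev$ or by $\Pi_\od$, according to parity. Split a wave packet of $r$ into these two parts. Each part has norm at most $C_\Lambda\|r\|_{L^2}$. The Cauchy--Schwarz inequality gives $|\ip\psi r_k|\le C_\Lambda\|r\|_{L^2}\D_k(\psi)^{1/2}$, as claimed.

When $w>0$, a uniform bound near $(w,k)$ is immediate, without the balance condition.

\emph{Step 2: duality.} For a finitely supported $a:\Z\to\{0,1,2,\dots\}$, put
\[
L_a=\prod_iL_{a_i}(e_i),\qquad m(a)=\prod_i(a_i+1).
\]
Think of $a$ as a configuration of $n=\sum_ia_i$ walkers. By the addition formula for Laguerre polynomials, the sum of $L_a$ over all configurations of $n$ walkers in a block of $l$ sites is the Laguerre polynomial of degree $n$ and parameter $2l-1$ in the energy of the block. Conditioning on that energy therefore averages the coefficients of the $L_a$, with weights $m(a)$, over rearrangements within the block.

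In particular, $Q$ and the balance condition both respect the degree $n$. Squared dual norms add over degrees. By Step 1 and polynomial approximation, we may assume that
\[
r_j=r=\sum_a\rho(a)L_a
\]
has a single degree $n\ge2$. If $r$ is balanced, then $\sum_a\rho(a)m(a)=0$.

For $\psi\in\cP$ of degree $n$, let $u(a)$ be the coefficient of $L_a$ in the formal sum $\sum_xe^{ikx}\tau_x\psi$. Shifting $a$ by one site multiplies $u(a)$ by $e^{ik}$, and
\begin{equation}\label{eq:pair}
\ip\psi r_k=\sum_a\overline{u(a)}\,\rho(a)m(a).
\end{equation}
Join two configurations if they have the same totals on all even bonds, or on all odd bonds. Then $\D_k(\psi)$ is a weighted sum of $|u(a)-u(a')|^2$ over edges modulo translation. Likewise, $\|\psi\|_k^2$ is a weighted sum of $|u(a)|^2$ over configurations modulo translation. For fixed $n$, all the weights lie between positive constants.

The graph has bounded degree, and it contains every nearest-neighbor move of one walker. A configuration $a$ is joined to its shift $a^+$ by $n$ such moves. Hence
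\begin{equation}\label{eq:shift}
\sum_{a\ \mathrm{mod\ translation}}|u(a^+)-u(a)|^2\le C_n\D_k(\psi).
\end{equation}

\emph{Step 3: passage to the limit.} Choose $\psi_j$ of degree $n$, with $\|\psi_j\|_{w_j,k_j}\le1$, that nearly attain the dual norms. Let $u_j$ be their coefficient functions. We pass to subsequences along which the upper limit is attained.

Suppose $(w,k)\ne(0,0)$. Then $u_j$ is bounded in $\ell^2$ modulo translation, either because $w>0$ or by \eqref{eq:shift}. Let $u$ be a pointwise limit. It is square summable modulo translation, and it has $(w,k)$-norm at most $1$ by Fatou's lemma. The finite sums \eqref{eq:pair} converge. Truncating $u$ approximates it by elements of $\cP$, which proves the assertion.

Now suppose $(w,k)=(0,0)$. The increments of $u_j$ along edges are bounded. After subtracting constants, which does not affect \eqref{eq:pair}, we may assume that $u_j\to u$ pointwise. Since $k_j\to0$, the increments of $u$ are translation invariant, and their Dirichlet sum is at most $1$.

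The graph is connected, so $u(a^+)-u(a)$ is constant. Since $n\ge2$, there are infinitely many configurations modulo translation, and \eqref{eq:shift} forces the constant to be zero. Thus $u$ is a function of the gaps between the walkers, which range over $\{0,1,\dots\}^{n-1}$.

Each edge changes the gaps by a bounded amount, and neighboring gap vectors are joined by paths of bounded length. Our Dirichlet sum is therefore comparable with the standard one on this orthant. There, every function with finite Dirichlet sum is a limit, in the Dirichlet seminorm, of finitely supported functions. To see this, reflect the function evenly to $\Z^{n-1}$. By the Fourier transform, a square-summable curl-free field is a limit of gradients of $\ell^2$ functions.

Finitely supported functions of the gaps correspond to elements of $\cP$. The pairing \eqref{eq:pair} is a finite combination of increments, so it is continuous in the Dirichlet seminorm. Its value at $u$ is therefore at most $\|r\|^*_{0,0}$ in modulus.
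\end{proof}

\section{Index of Notation}

{\setlength\parindent{0pt}\setlength\parskip{0.3em}
$\Gamma$, $M_\Gamma$ -- Plate and mirror, \S\ref{ss:model}

$J_x(t)$, $\hat c(k,t)$ -- Integrated current and energy correlation, \S\ref{ss:model}

$\m$, $\theta$, $b_\Gamma$, $\alpha$ -- Medium, haze, reflection probability and transparency, \S\ref{s:elem}

$\sigma$, $S$ -- Measure on plates and generator of the haze, \S\ref{s:elem}

$\Pi$, $Q$, $\D$ -- Projection onto energies, reference model and its form, \S\ref{ss:fourier}

$R$, $B$, $\cH_k$, $\e$, $s_k$ -- See \S\ref{ss:fourier}

$\Delta_\m(w,k)$ -- Diffusivity, \eqref{eq:Delta}

$\Rightarrow$ -- Convergence of media over bounded times, \eqref{eq:conv}
}

\begin{thebibliography}{99}
\bibitem{ABS} O. Angel, K. Burdzy and S. Sheffield, \emph{Deterministic approximations of random reflectors}, Trans. Amer. Math. Soc. \textbf{365} (2013), 6367--6383.
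\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Obshch. \textbf{23} (1970), 3--36.
\bibitem{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE \textbf{11} (2025).
\bibitem{BO} C. Bernardin and S. Olla, \emph{Transport properties of a chain of anharmonic oscillators with random flip of velocities}, J. Stat. Phys. \textbf{145} (2011), 1224--1255.
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, \emph{Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma)}, arXiv:2602.04407.
\bibitem{BBS} C. Boldrighini, L. A. Bunimovich and Ya. G. Sinai, \emph{On the Boltzmann equation for the Lorentz gas}, J. Stat. Phys. \textbf{32} (1983), 477--501.
\bibitem{BLR} F. Bonetto, J. L. Lebowitz and L. Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, in Mathematical Physics 2000, Imperial College Press, 2000, 128--150.
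\bibitem{BK} J. Bricmont and A. Kupiainen, \emph{Diffusion in energy conserving coupled maps}, Comm. Math. Phys. \textbf{321} (2013), 311--369.
\bibitem{BLPS} L. Bunimovich, C. Liverani, A. Pellegrinotti and Yu. Suhov, \emph{Ergodic systems of $n$ balls in a billiard table}, Comm. Math. Phys. \textbf{146} (1992), 357--396.
\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai, \emph{Statistical properties of Lorentz gas with periodic configuration of scatterers}, Comm. Math. Phys. \textbf{78} (1981), 479--497.
\bibitem{CLO} G. Canestrari, C. Liverani and S. Olla, \emph{Heat equation from a deterministic dynamics}, arXiv:2310.13338.
\bibitem{DL} D. Dolgopyat and C. Liverani, \emph{Energy transfer in a fast-slow Hamiltonian system}, Comm. Math. Phys. \textbf{308} (2011), 201--225.
\bibitem{Feres} R. Feres, \emph{Random walks derived from billiards}, in Dynamics, Ergodic Theory, and Geometry, MSRI Publ. \textbf{54}, 2007, 179--222.
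\bibitem{Gal} G. Gallavotti, \emph{Divergences and the approach to equilibrium in the Lorentz and the wind-tree models}, Phys. Rev. \textbf{185} (1969), 308--322.
\bibitem{GG} P. Gaspard and T. Gilbert, \emph{Heat conduction and Fourier's law by consecutive local mixing and thermalization}, Phys. Rev. Lett. \textbf{101} (2008), 020601.
\bibitem{KMP} C. Kipnis, C. Marchioro and E. Presutti, \emph{Heat flow in an exactly solvable model}, J. Stat. Phys. \textbf{27} (1982), 65--74.
\bibitem{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.
\bibitem{LW} C. Liverani and M. P. Wojtkowski, \emph{Ergodicity in Hamiltonian systems}, Dynamics Reported \textbf{4} (1995), 130--202.
\bibitem{OS} S. Olla and M. Sasada, \emph{Macroscopic energy diffusion for a chain of anharmonic oscillators}, Probab. Theory Related Fields \textbf{157} (2013), 721--775.
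\bibitem{Plakhov} A. Plakhov, \emph{Exterior Billiards: Systems with Impacts Outside Bounded Domains}, Springer, 2012.
\bibitem{Rudzis} P. Rudzis, \emph{Rough collisions}, arXiv:2203.09102.
\bibitem{Sasada} M. Sasada, \emph{Spectral gap for stochastic energy exchange model with nonuniformly positive rate function}, Ann. Probab. \textbf{43} (2015), 1663--1711.
\bibitem{Simon} B. Simon, \emph{Fifteen problems in mathematical physics}, in Perspectives in Mathematics, Birkh\"auser, 1984, 423--454.
\end{thebibliography}

\end{document}
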